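\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathfrak H}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Optimal estimation for Hermite processes]{General variations of Hermite processes and optimal estimation of the self-similarity parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Hermite process of order $q\ge2$ and index $H\in(\frac12,1)$, observed at $N$ equally spaced times in $[0,1]$. Its quadratic variation has a Rosenblatt limit and estimates $H$ at the rate $N^{(2-2H)/q}\log N$. We expand the variation associated with any square-integrable function of the increments as a finite sum of Hermite variables plus an asymptotically Gaussian remainder, and we determine which Hermite variables occur. Cancelling them gives explicit, asymptotically normal estimators of $H$, with rate $\sqrt N\log N$ if the scale is known and $\sqrt N$ if it is not. Both rates are minimax optimal for all $q$ and $H$. We also prove local asymptotic normality and construct efficient estimators, at every $H$ if the scale is known and at almost every $H$ otherwise.
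\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Hermite processes are the limits in the non-central limit theorems of \cite{DM,Ta}. The process of order $q=1$ is fractional Brownian motion (fBm), whose statistical theory is well developed. From $N$ equally spaced observations in $[0,1]$, its index $H$ can be estimated at the rate $\sqrt N\log N$ when the scale is known, and at the rate $\sqrt N$ when it is not. The model is locally asymptotically normal (LAN), and these rates are optimal; see \cite{BF} and its references.

The processes of order $q\ge2$ have the same covariance as fBm, but their variations behave differently. Chronopoulou, Tudor and Viens \cite{CTV} proved that the centered quadratic variation, multiplied by $N^{(2-2H)/q}$, converges in $L^2(\Omega)$ to a Rosenblatt variable. Their estimator of $H$ has the rate $N^{(2-2H)/q}\log N$, in which the exponent is less than $1/q$. Longer filters do not remove the Rosenblatt limit \cite{CTV2}. Assaad \cite{As} has recently obtained the same kind of limit, with a rate of convergence, for rough generalized Hermite processes. Polynomial functionals of Hermite-driven moving averages are treated in \cite{GNNS}.

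Gaussian limits have been reached in two ways. For $q=2$ and part of the range of $H$, Tudor and Viens \cite{TV} subtract from the quadratic variation an $H$-dependent multiple of the last observation. It is explained in \cite{CTV} why this device is unavailable for $q>2$. For all $q$, Ayache and Tudor \cite{AT} obtain an asymptotically normal estimator by keeping only a few well-separated increments; see \cite{LT,ALT} for wavelet and power variation versions. At mesh $1/N$ these statistics have $N^{o(1)}$ terms, so their rate is slower than every power of $N$. To our knowledge, the optimal rate has not been determined for any $q\ge2$. We determine it here, together with the optimal asymptotic variance.

\subsection{Main results: summary and discussion}
Fix $q\ge2$ and $H\in(\frac12,1)$, and put
\[
\alpha=\frac{2-2H}{q},\qquad M=\lfloor1/\alpha\rfloor,\qquad
d_m^2=\frac{(1-m\alpha)(2-m\alpha)}{2\,m!}\quad(0\le m<1/\alpha).
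\]
In Section \ref{prelim} we define processes $Y^{(m)}$, $0\le m<1/\alpha$, from one white noise. Here $Y^{(0)}_t=t$, and for $m\ge1$ the process $d_mY^{(m)}$ is a standard Hermite process of order $m$ and index $1-m\alpha/2$. The observed process is $Z=d_qY^{(q)}$. Set
\begin{equation}\label{Xa}
X_i=Z_i-Z_{i-1},\qquad
X_i(a)=d_q\sum_{k=0}^q\binom qk a^k\big(Y^{(q-k)}_i-Y^{(q-k)}_{i-1}\big).
\end{equation}
Thus $X_i(a)$ is the increment obtained when the constant $a$ is added to the underlying fractional Gaussian noise. Let $f:\R^w\to\R$ be a Borel function with $\E f(X_1,\dots,X_w)^2<\infty$. We shall see that
\begin{equation}\label{Phi}
\Phi_f(a)=\E f(X_1(a),\dots,X_w(a))=\sum_{m\ge0}c_m(f)a^m
\end{equation}
is an entire function. With $\Delta_i=Z_{i/N}-Z_{(i-1)/N}$, define the variation
\[
V_N(f)=\frac1N\sum_{i=0}^{N-w}\big[f(N^H\Delta_{i+1},\dots,N^H\Delta_{i+w})-c_0(f)\big].
\]

\begin{theorem}\label{thm1}
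For every such $f$,
\[
V_N(f)=\sum_{1\le m<1/\alpha}c_m(f)N^{-m\alpha/2}\,Y^{(m)}_1+R_N,
\]
where the remainder behaves as follows.
\begin{itemize}
\item If $M\alpha<1$ or $c_M(f)=0$, then $N\E R_N^2$ has a finite limit $s^2\ge0$, and $\sqrt N R_N$ converges in law to $\mathcal N(0,s^2)$.
\item Otherwise the same holds with $N/\log N$ in place of $N$, and $s^2=2\,M!\,c_M(f)^2$.
\end{itemize}
\end{theorem}

The main theorem of \cite{CTV} is the leading term of this expansion for $f(x)=x^2$. Theorem \ref{thm1} also covers non-integer powers and indicator functions. The next result describes the full extent of the reproduction property found in \cite{CTV}. Call an integer $m\ge0$ \emph{admissible} if $q$ is odd or $m$ is even.

\begin{theorem}\label{thm2}
If $m$ is not admissible, then $c_m(f)=0$ for all $f$. If $m$ is admissible and $1\le m<1/\alpha$, there is a polynomial $p_m$ such that $N^{m\alpha/2}V_N(p_m)\to Y_1^{(m)}$ in $L^2(\Omega)$.
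\end{theorem}

For odd $q$, in particular, the variations of $Z$ recover the underlying fBm.

Suppose now that we observe $\sigma Z_{i/N}$, $0\le i\le N$, where $\sigma>0$. We combine quadratic variations at several lags so that all the Hermite terms cancel. Let
\[
Q_j=\frac1N\sum_{i=0}^{N-2^j}\big(\sigma Z_{(i+2^j)/N}-\sigma Z_{i/N}\big)^2,\qquad 0\le j\le q+1.
\]
For $h\in(\frac12,1)$ put $x_k(h)=4^{h+k(1-h)/q}$, and define
\begin{gather*}
\pi_h(x)=\prod_{k=1}^q\frac{x-x_k(h)}{x_0(h)-x_k(h)}=\sum_{j=0}^q\omega_j(h)x^j,\\
A_N(h)=\sum_{j=0}^q\omega_j(h)Q_j,\qquad B_N(h)=\sum_{j=0}^q\omega_j(h)Q_{j+1}.
\end{gather*}
Let $\hat H_N$ be a root of $A_N(h)=\sigma^2N^{-2h}$, and let $\check H_N$ be a root of $B_N(h)=4^hA_N(h)$. In each case take the root closest to $\frac12\log_2(Q_1/Q_0)$, and take the value $\frac34$ if this rule does not single out a root. Note that $\check H_N$ does not use $\sigma$.

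\begin{theorem}\label{thm3}
For all $q\ge2$ and $H\in(\frac12,1)$ there are $s_0,s_1\in(0,\infty)$ such that, in law,
\[
\sqrt N\log N\,(\hat H_N-H)\to\mathcal N(0,s_0^2),\qquad
\sqrt N\,(\check H_N-H)\to\mathcal N(0,s_1^2).
\]
\end{theorem}

The order $q$ need not be known (Remark \ref{order}). Our last theorem shows that these rates are optimal and identifies the best variance. A model with likelihood $L^\theta_N$ is LAN at $\theta$, with rate $r_N$ and information $\I$, if for all bounded sequences $v_N$
\[
\log\big(L_N^{\theta+v_N/r_N}/L_N^\theta\big)=v_N\cdot\xi_N-\tfrac12v_N\cdot\I v_N+o_{\PP}(1)
\]
under $\theta$, where $\xi_N\to\mathcal N(0,\I)$ in law.

\begin{theorem}\label{thm4}
For all $q\ge2$ and $H\in(\frac12,1)$, the Fisher information of $e^\vartheta(X_1,\dots,X_N)$ for $(\vartheta,H)$, divided by $N$, converges to a positive definite matrix $\I=\I(q,H)$.
\begin{enumerate}
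\item[(i)] Let $\sigma$ be known. At every $H$ the model is LAN with rate $r_N=\sqrt N\log N$ and information $\I_{11}$. All estimators $T_N$ satisfy
\[
\lim_{c\to\infty}\liminf_{N\to\infty}\sup_{|h-H|\le c/r_N}\E_h\big[r_N^2(T_N-h)^2\big]\ge1/\I_{11},
\]
and there is an estimator with $r_N(H_N^*-H)\to\mathcal N(0,1/\I_{11})$ in law for every $H$.
\item[(ii)] Let $\sigma$ be unknown. For every $(\sigma,H)$ there is $c>0$ such that, for large $N$, every estimator of the index errs by at least $c/\sqrt N$ with probability at least $\frac14$ under one of the parameters $(\sigma,H)$ and $(\sigma N^{2c/\sqrt N},H+2c/\sqrt N)$.
\item[(iii)] For Lebesgue almost every $H$ and every $\sigma$, the model parametrized by $(\log(\sigma N^{-H}),H)$ is LAN with rate $\sqrt N$ and information $\I$. The local asymptotic minimax bound for the index is then $(\I^{-1})_{22}$, and it is the asymptotic variance of an asymptotically normal estimator.
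\end{enumerate}
\end{theorem}

We have no closed formula for $\I$. The efficient estimators use the likelihood, so they are not explicit as those of Theorem \ref{thm3} are. We do not know whether the exceptional set in (iii) is empty.

Several ingredients are borrowed. Reading a rank from the derivatives of a shifted mean is the idea behind the power rank of Ho and Hsing \cite{HH}. Our Gaussian limits follow the proof by contractions of the Breuer--Major theorem \cite{BM}, as in \cite[Chapter 7]{NP}. Limit theorems for functions of infinite-dimensional Gaussian sequences appear in \cite{DZ,DRZ}, but we do not use them: here the first nonzero $c_m$ may come later than the Hermite rank. The weights $\omega_j$ are a Richardson extrapolation. Writing a score as a conditional expectation of a Skorohod integral is Gobet's method \cite{Go}. Malliavin nondegeneracy of a fixed number of increments is proved for all $q$ by Moldavskaya \cite{Mo}, who also lowers the degree by directional derivatives. We need bounds that are linear in $N$, and obtain them from directions that move one increment at a time. The main step towards LAN is Proposition \ref{score}, which approximates the score by a variation.

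Section \ref{prelim} contains preliminaries. Theorems \ref{thm1}--\ref{thm4} are proved, in this order, in Sections \ref{var}--\ref{opt}.

\section{Preliminaries}\label{prelim}

\subsection{Wiener chaos}
Let $W$ be an isonormal Gaussian process on $\HH=L^2(\R)$ that generates the $\sigma$-field. We write $I_n$ for multiple integrals, $\otimes_l$ for contractions, $D$ for the Malliavin derivative, $D_gF=\langle DF,g\rangle$, and $\delta$ for the adjoint of $D$; see \cite{Nu}. Recall that $\E\delta(u)^2\le\E\|u\|^2+\E\|Du\|^2$. For a random variable, $\|\cdot\|$ is the norm of $L^2(\Omega)$. Constants $C$ may depend on $q$ and $H$.

We use the following criterion of Nualart--Peccati and Peccati--Tudor \cite[Theorem 6.3.1]{NP}. Let $F_N=\sum_{n=1}^{n_0}I_n(f_{n,N})$ with symmetric kernels. Suppose that each $\|f_{n,N}\|$ converges and that $\|f_{n,N}\otimes_lf_{n,N}\|\to0$ for $1\le l<n$. Then $F_N\to\mathcal N(0,\lim\E F_N^2)$ in law.

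The unitary maps $g\mapsto g(\cdot-i)$ and $g\mapsto r^{-1/2}g(\cdot/r)$ induce transformations $\tau_i$ and $\Lambda_r$ of random variables, which preserve joint laws. The shift $\tau_1$ is mixing.

\subsection{The Hermite processes}
Let $k_s(x)=c\,(s-x)_+^{-(1+\alpha)/2}$, where $c>0$ is chosen so that $\int k_sk_t\,dx=|s-t|^{-\alpha}$. For bounded, compactly supported $\varphi$ and $0\le m<1/\alpha$, set
\[
K_m\varphi=\int\varphi(s)k_s^{\otimes m}ds,\qquad Y^{(m)}(\varphi)=I_m(K_m\varphi),\qquad Y^{(m)}_t=Y^{(m)}(1_{[0,t]}).
\]
This is the moving-average representation. We have $\|K_m\varphi\|^2=\iint\varphi(s)\varphi(t)|s-t|^{-m\alpha}ds\,dt$, and
\begin{equation}\label{scal}
\E(Y^{(m)}_t)^2=d_m^{-2}t^{2-m\alpha},\qquad \Lambda_rY^{(m)}_t=r^{m\alpha/2-1}Y^{(m)}_{rt}.
\end{equation}
For a bounded interval $J$, let $\HH_J$ be the closure of the set of $K_1\varphi$ with $\varphi$ vanishing off $J$.

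The operator $K_1$ is a Fourier multiplier, whose symbol $\mu$ satisfies $|\mu(\lambda)|^2=c'|\lambda|^{\alpha-1}$. For Lipschitz, compactly supported $\psi$, define $e_\psi\in\HH$ by $\hat e_\psi=\hat\psi/\bar\mu$. Then
\begin{equation}\label{dual}
\langle K_1\varphi,e_\psi\rangle=\int\varphi\psi,\qquad \|e_\psi\|^2\le C\int(\psi^2+\psi'^2).
\end{equation}
The dilation that defines $\Lambda_r$ sends $e_\psi$ to $r^{-\alpha/2}e_{\psi(\cdot/r)}$. The space $\{e_\psi:\psi\in C_c^\infty\}$ is dense in $\HH$, because it is translation invariant and contains a function whose Fourier transform is nonzero almost everywhere.

\begin{lemma}\label{loc}
Let $1\le m<1/\alpha$. If $\varphi$ vanishes off $J$, then $K_m\varphi\in\HH_J^{\otimes m}$. Moreover $K_m\varphi\otimes_1e_\psi=K_{m-1}(\varphi\psi)$, so that $D_{e_\psi}Y^{(m)}(\varphi)=mY^{(m-1)}(\varphi\psi)$.
\end{lemma}

\begin{proof}
Let $k^\eps_s=\eps^{-1}K_1 1_{[s,s+\eps]}$. Both $\int k_s^\eps k_t$ and $\int k_s^\eps k_t^\eps$ are at most $C|s-t|^{-\alpha}$, and both tend to $|s-t|^{-\alpha}$ for $s\ne t$. By dominated convergence, $\int\varphi(s)(k_s^\eps)^{\otimes m}ds\to K_m\varphi$ in norm. This proves the first claim when the support of $\varphi$ is interior to $J$, and a further limit gives the general case. The second claim follows because $\langle k_s^\eps,e_\psi\rangle\to\psi(s)$ uniformly in $s$.
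\end{proof}

\subsection{Local random variables}
Let $e=e_\psi$, where $\psi=1$ on $J$. For $u\in\HH_J^{\otimes n}$ put $c(u)=\langle u,e^{\otimes n}\rangle$. By \eqref{dual}, this does not depend on the choice of $\psi$.

\begin{definition}
A square-integrable variable $F=\sum_nI_n(f_n)$ is \emph{local on $J$} if $f_n\in\HH_J^{\otimes n}$ for all $n$, that is, if $F$ is measurable with respect to $\{W(g):g\in\HH_J\}$. We then put $c_n(F)=c(f_n)$. We call $F$ \emph{flat} if $c_0(F)=\dots=c_M(F)=0$.
\end{definition}

The coefficients are invariant under shifts. Scaling and Lemma \ref{loc} give
\begin{equation}\label{coef}
\begin{gathered}
c_n(\Lambda_rF)=r^{n\alpha/2}c_n(F),\qquad |c_n(F)|\le C_n|J|^{n\alpha/2}\|F\|,\\
c_n(Y^{(m)}_1)=1_{\{n=m\}}.
\end{gathered}
\end{equation}
We also have $\sum_nc_n(F)a^n=\E[F\exp(aW(e)-a^2\|e\|^2/2)]$, an entire function of $a$. By the Cameron--Martin theorem, this is the mean of $F$ after translating $W$ by $ae$. If $J=[0,w]$, Lemma \ref{loc} shows that $X_1,\dots,X_w$ are local on $J$ and that the translation turns $X_i$ into $X_i(a)$. Hence $F=f(X_1,\dots,X_w)$ is local, and $c_n(F)$ is the coefficient $c_n(f)$ of \eqref{Phi}.

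\section{General variations of the Hermite process}\label{var}

We first show that flat variables have short memory, uniformly over all scales.

\begin{lemma}\label{cov}
Fix $\eta>0$. Let $J,J'$ be intervals of lengths $r\le r'$, at distance $R\ge\eta r'$, and put $\rho=(rr'/R^2)^{\alpha/2}$. There is $C=C(\eta)$ such that, for $u\in\HH_J^{\otimes n}$ and $v\in\HH_{J'}^{\otimes n}$,
\begin{align}
|\langle u,v\rangle|&\le(C\rho)^n\|u\|\|v\|,\label{cova}\\
|\langle u,v\rangle|&\le n(C\rho)^n\frac rR\|u\|\|v\|\qquad\text{if }c(u)=0.\label{covb}
\end{align}
If $F$ is local on $J$ and flat, and $G$ is local on $J'$, then
\begin{equation}\label{covc}
|\E[FG]|\le C\Big(\rho\,\frac rR+\rho^{M+1}\Big)\|F\|\|G\|.
\end{equation}
\end{lemma}

\begin{proof}
Extend $\psi\in C^1(J)$ by joining it linearly to zero over a length $r$ on each side. By \eqref{dual} and scaling, for $\varphi$ vanishing off $J$,
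\begin{equation}\label{test}
\Big|\int\varphi\psi\Big|\le Cr^{\alpha/2}\big(\sup_J|\psi|+r\sup_J|\psi'|\big)\|K_1\varphi\|.
\end{equation}
Let $\kappa$ be smooth on $J\times J'$, and put $B_\kappa(K_1\varphi_1,K_1\varphi_2)=\iint\varphi_1(s)\varphi_2(t)\kappa(s,t)\,ds\,dt$. Applying \eqref{test} in each variable shows that $B_\kappa$ is a bilinear form on $\HH_J\times\HH_{J'}$ with
\[
\|B_\kappa\|\le C(rr')^{\alpha/2}\max_{i,j\in\{0,1\}}r^i\,r'^j\sup|\partial_s^i\partial_t^j\kappa|.
\]
The kernel $|s-t|^{-\alpha}$ gives the scalar product, which we call $B$. Fix $s_0\in J$, and let $B'$ be the form with kernel $|s_0-t|^{-\alpha}$. Then $\|B\|,\|B'\|\le C\rho$ and $\|B-B'\|\le C\rho r/R$. Taking tensor powers gives \eqref{cova}. Since $B'(g,g')$ is $c(g)$ times a linear form in $g'$, we have $B'^{\otimes n}(u,v)=0$ when $c(u)=0$. Telescoping $B^{\otimes n}-B'^{\otimes n}$ then gives \eqref{covb}.

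For \eqref{covc}, expand $\E[FG]$ by chaos. Use \eqref{covb} for $n\le M$, and use $\min\{1,(C\rho)^n\}\le(C\rho)^{M+1}$ for $n>M$.
\end{proof}

Put $\beta=(M+1)\alpha$, so that $1<\beta\le1+\alpha$. Let $F,G$ be flat and local on $[0,w]$, $w\ge1$. By \eqref{covc}, $|\E[F\tau_iG]|\le C(w/|i|)^\beta\|F\|\|G\|$ for $|i|\ge2w$. Hence, with $C$ independent of $w$,
\begin{equation}\label{sum}
\sum_{i\in\mathbb Z}|\E[F\,\tau_iG]|\le Cw\|F\|\|G\|.
\end{equation}
Write
\[
[F,G]=\sum_{i\in\mathbb Z}\E[F\,\tau_iG],\qquad \Sigma_NF=\sum_{i=0}^{N-w}\tau_iF.
\]
We use $\Sigma_N$ for non-flat variables too. Enlarging $w$ changes $\Sigma_NF$ by $O(1)$ in $L^2(\Omega)$, which will never matter. For flat $F$ we have
\begin{equation}\label{varb}
\|\Sigma_NF\|^2\le CNw\|F\|^2,\qquad N^{-1}\|\Sigma_NF\|^2\to[F,F].
\end{equation}
In particular, the symmetric form $[\cdot,\cdot]$ is nonnegative.

\begin{proposition}\label{clt}
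Let $F$ be local on $J=[0,w]$.
\begin{enumerate}
\item[(a)] If $F$ is flat, then $N^{-1/2}\Sigma_NF\to\mathcal N(0,[F,F])$ in law.
\item[(b)] If $M\alpha=1$ and $c_n(F)=0$ for $n<M$, then $(N\log N)^{-1/2}\Sigma_NF$ converges in law to $\mathcal N(0,2\,M!\,c_M(F)^2)$, and the variances converge.
\item[(c)] If $F$ is flat, then $\E[\Sigma_NF\cdot\Lambda_NP]=o(\sqrt N)$ for every $P\in L^2(\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{varb}, it suffices to treat a dense set of flat variables. Split $\HH_J$ into $\ker c$ and its one-dimensional orthogonal complement. We may then take $F$ to be a finite sum of terms $I_n(g_1\otimes\dots\otimes g_n)$ with $g_j\in\HH_J$, where some $g_j$ lies in $\ker c$ if $n\le M$. Each chaos component of $F$ is flat, so the normalized variances converge.

It remains to bound the contractions. Let $u,v$ be two such tensors of order $n$, let $u_i,v_i$ be their shifts, and let $1\le l<n$. With all indices between $0$ and $N-w$,
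\begin{equation}\label{contr}
\Big\|\sum_{i,j}u_i\otimes_lv_j\Big\|^2=\sum_{i,j,i',j'}a(i-j)\,a(i'-j')\,b(i-i')\,b'(j-j').
\end{equation}
Here $a$ is the product of the $l$ scalar products between contracted factors. The function $b$ is the product of the scalar products of the other $n-l$ factors of $u$ with their shifts, and $b'$ is defined likewise from $v$. By Lemma \ref{cov}, each scalar product at lag $i$ is $O(\gamma(i))$, where $\gamma(i)=(1+|i|)^{-\alpha}$. It is summable in $i$ if one of its two factors lies in $\ker c$.

If $n\le M$, then either $a$ is summable or both $b$ and $b'$ are. In each case \eqref{contr} is at most $C\sum_{i,j}\gamma(i-j)=o(N^2)$.

For any $n$, the inequality $x^ly^{n-l}\le x^n+y^n$, with $x=\gamma(i-j)$ and $y=\gamma(i-i')$, bounds \eqref{contr} by
\begin{equation}\label{tree}
CN\gamma_n\gamma_l\gamma_{n-l},\qquad \gamma_p=\sum_{|i|\le N}\gamma(i)^p.
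\end{equation}
If $n>M$, then $\gamma_n$ is bounded and $(1-l\alpha)_++(1-(n-l)\alpha)_+<1$. Since $\gamma_p\le CN^{(1-p\alpha)_+}\log N$, the bound is again $o(N^2)$. The criterion of Section \ref{prelim} applies.

(b) Let $g=K_11_{[0,1]}$, so that $c(g)=1$. The variable $F-c_M(F)I_M(g^{\otimes M})$ is flat, so its contribution is negligible. Since $\langle g,g(\cdot-i)\rangle\sim|i|^{-\alpha}$, the variance of $\Sigma_NI_M(g^{\otimes M})$ is asymptotic to $2\,M!\,N\log N$. For $n=M$ the bound \eqref{tree} is $O(N^2\log N)=o((N\log N)^2)$, and the criterion applies again.

(c) By \eqref{varb} and density, we may take $P=I_n(e_\psi^{\otimes n})$ with $\psi\in C_c^\infty$. Then $\Lambda_NP=N^{-n\alpha/2}I_n(e_{\psi(\cdot/N)}^{\otimes n})$. By \eqref{test}, the linear forms $\langle\cdot,e_{\psi(\cdot/N)}\rangle$ and $\psi(i/N)c(\cdot)$ on $\HH_{J+i}$ differ by $O(1/N)$ in norm, uniformly in $i$. Therefore
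\[
\E[\tau_iF\cdot\Lambda_NP]=n!\,N^{-n\alpha/2}\big(\psi(i/N)^nc_n(F)+O(1/N)\big).
\]
The sum over $i$ is $O(1)$ if $n\le M$, and $O(N^{1-\beta/2})$ if $n>M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let
\[
F=f(X_1,\dots,X_w)-\sum_{0\le m<1/\alpha}c_m(f)Y_1^{(m)}.
\]
By \eqref{scal}, $\Lambda_NR_N=N^{-1}\Sigma_NF+O(1/N)$ in $L^2(\Omega)$. By \eqref{coef}, $c_n(F)=0$ for $n<1/\alpha$, and $c_n(F)=c_n(f)$ otherwise. In the first case of the theorem $F$ is flat, and Proposition \ref{clt}(a) with \eqref{varb} gives the result, with $s^2=[F,F]$. In the second case, use Proposition \ref{clt}(b).
\end{proof}

\section{Which Hermite variables are reproduced}\label{rep}

We start with squares. Sum \eqref{Xa} over $1\le i\le2^j$, and use \eqref{scal} and the orthogonality of the chaoses. For $f(y)=(y_1+\dots+y_{2^j})^2$ this gives
\begin{equation}\label{quad}
\Phi_f(a)=\sum_{k=0}^qb_k\,x_k(H)^j\,a^{2k},\qquad b_k=\binom qk^2\frac{d_q^2}{d_{q-k}^2}>0.
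\end{equation}

\begin{remark}
For the quadratic variation $V_N$, Theorem \ref{thm1} reads
\[
V_N=\sum_{1\le k\le q,\ 2k\alpha<1}b_kN^{-k\alpha}Y_1^{(2k)}+R_N.
\]
Since $2\alpha<1$, we recover $N^\alpha V_N\to b_1Y_1^{(2)}$, which is \cite[Theorem 1.1]{CTV}. By Proposition \ref{clt}, the component of $V_N$ in the chaos of order $2k$ is asymptotically Gaussian when $2k\alpha\ge1$. The Hermite limits in \cite[Theorem 1.2]{CTV} should thus be read under the condition $2k\alpha<1$, which is also needed for them to exist.
\end{remark}

\begin{proposition}\label{jets}
If $m$ is not admissible, then $c_m(f)=0$ for all $f$. There are an integer $w_0$ and polynomials $p_m$ on $\R^{w_0}$, indexed by the admissible $m\le M$, such that $c_n(p_m)=1_{\{n=m\}}$ for $0\le n\le M$.
\end{proposition}

\begin{proof}
If $q$ is even, every function of the $X_i$ is invariant under $W\mapsto-W$, so its odd chaos components vanish. This proves the first claim.

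Let $\mathcal J\subset\R[a]/(a^{M+1})$ be the set of classes of $\Phi_p$, where $p$ ranges over the polynomials in finitely many variables. It is a linear subspace, hence closed, and it contains $1$. Given $p$ and $p'$, multiply $p$ by $p'$ with its variables shifted by $i$. By mixing, the function $\Phi$ of this product tends pointwise to $\Phi_p\Phi_{p'}$ as $i\to\infty$. These functions are polynomials of bounded degree, so their coefficients converge. Thus $\mathcal J$ is an algebra.

By \eqref{quad}, $\mathcal J$ contains an element $b_1a^2+O(a^4)$. For even $q$, its powers span all even classes. For odd $q$ and $p(y)=y^3$,
\[
c_1(p)=3qd_q^3\,\E\big[(Y_1^{(q)})^2\,Y_1^{(q-1)}\big]>0.
\]
Indeed, $q-1$ is even and the kernel $K_m1_{[0,1]}$ is nonnegative, and positive on $(-\infty,1)^m$, so the product formula gives a positive value. Hence $\mathcal J$ contains an element $a+O(a^2)$, whose powers span all classes.
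\end{proof}

Theorem \ref{thm2} follows by applying Theorem \ref{thm1} to $p_m$. Below we write $P_m=p_m(X_1,\dots,X_{w_0})$.

\section{Explicit estimators of $H$ and their asymptotics}\label{est}

Consider the following two quadratic polynomials in the increments:
\[
G_0=\sum_{j=0}^q\omega_j(H)Z_{2^j}^2-1,\qquad
G_1=\sum_{j=0}^q\omega_j(H)\big(Z_{2^{j+1}}^2-4^HZ_{2^j}^2\big).
\]
We have $b_0=1$, $x_0(H)=4^H$ and $\pi_H(x_k(H))=1_{\{k=0\}}$. By \eqref{quad}, all the coefficients $c_n(G_0)$ and $c_n(G_1)$ therefore vanish.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let a bar denote multiplication by $\sigma^{-2}N^{2H}$. Up to $O_\PP(1/N)$, the quantities $\bar A_N(H)-1$ and $\bar B_N(H)-4^H\bar A_N(H)$ are the variations associated with $G_0$ and $G_1$. By Theorem \ref{thm1}, after multiplication by $\sqrt N$ they converge in law to $\mathcal N(0,[G_0,G_0])$ and $\mathcal N(0,[G_1,G_1])$.

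The same theorem gives $\bar Q_j\to4^{jH}$ in probability. Hence $\frac12\log_2(Q_1/Q_0)\to H$. Moreover, on a small compact neighborhood $U$ of $H$, we have $\bar A_N(h)\to\pi_h(4^H)\ge\frac12$ and $\bar B_N(h)\to4^H\pi_h(4^H)$ in $C^1(U)$, in probability. On $U$ the two estimating equations can be written as $\Psi_N(h)=0$, with
\[
\Psi_N(h)=h-H+\frac{\log\bar A_N(h)}{2\log N}\qquad\text{and}\qquad \Psi_N(h)=\bar B_N(h)-4^h\bar A_N(h)
\]
respectively. Their limits in $C^1(U)$ are $\Psi(h)=h-H$ and $\Psi(h)=(4^H-4^h)\pi_h(4^H)$. Both have a simple zero at $H$, and we shrink $U$ so that $\Psi'\neq0$ on $U$.

With probability tending to one, $\Psi_N$ has exactly one root in $U$. This root tends to $H$, so it is the one selected. By the mean value theorem it equals $H-(1+o_\PP(1))\Psi_N(H)/\Psi'(H)$. The two limits follow, with
\[
s_0^2=\tfrac14[G_0,G_0],\qquad s_1^2=(4^H\log4)^{-2}[G_1,G_1].
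\]
These numbers are positive by \eqref{CR} below.
\end{proof}

The proof also shows that
\begin{equation}\label{pilot}
\tfrac12\log A_N(\check H_N)=\log(\sigma N^{-H})+O_\PP(N^{-1/2}).
\end{equation}

\begin{remark}\label{order}
The order can be estimated first. Let $\mu_{k,h}$ be the law at time $1$ of the standard Hermite process of order $k$ and index $h$. Let $\mu_N$ be the empirical law of the $\sigma\Delta_i/\sqrt{Q_0}$, and use the distance $d(\mu,\mu')=\int|\hat\mu-\hat\mu'|e^{-t^2}dt$. By \eqref{cova} and Theorem \ref{thm1}, both $d(\mu_N,\mu_{q,H})$ and the error of $\tilde H=\frac12\log_2(Q_1/Q_0)$ are $O_\PP(N^{-\alpha/2})$. The map $h\mapsto\mu_{k,h}$ is locally Lipschitz, by the smoothness in $h$ shown at the start of Section \ref{opt}. Also $\mu_{k,H}\ne\mu_{q,H}$ for $k\ne q$, since the logarithm of the tail in the $k$th chaos is of order $-x^{2/k}$ \cite[Theorem 6.12]{Ja}. So the least $k\ge2$ with $d(\mu_N,\mu_{k,\tilde H})\le1/\log N$ equals $q$ with probability tending to one.
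\end{remark}

\section{Fisher information and optimality}\label{opt}

\subsection{The information grows at most linearly}
A superscript $h$ will indicate that the index is $h$, the noise $W$ being the same. For $m\le q$, the kernel $K_m1_{[0,1]}(x)$ is a smooth function of $\alpha$ times the integral of $\Pi^{-(1+\alpha)/2}$ over $\{s\in[0,1]:s>\max x_j\}$, where $\Pi=\prod_j(s-x_j)$. The derivatives of this integrand in $\alpha$ are locally dominated by $C(\Pi^{-(1+\alpha_1)/2}+\Pi^{-(1+\alpha_2)/2})$, with $0<\alpha_1<\alpha<\alpha_2<1/q$. Hence the kernel is a smooth $L^2$-valued function of $h$. By hypercontractivity, $Y_1^{(m)}$ is smooth in $h$ in every $L^p(\Omega)$, $p<\infty$. The derivative $\dot X^h_i$ of $X_i^h$ lies in the $q$th chaos.

For $\theta=(\vartheta,h)$ put $X^\theta=e^\vartheta(X_1^h,\dots,X_N^h)$, and put $X=X^{(0,H)}$. A function of $w\le N$ variables is applied to the first $w$ coordinates. From now on, a \emph{smooth} function on $\R^w$ is a $C^\infty$ function all of whose derivatives have polynomial growth.

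\begin{lemma}\label{ibp}
For $U_1,\dots,U_N\in\mathbb D^{1,4}$ there is a centered variable $T$ such that, for all smooth $\phi$,
\[
\E\sum_{i=1}^NU_i\,\partial_i\phi(X)=\E[T\phi(X)],\qquad \E T^2\le C\sum_{i=1}^N\|U_i\|_{1,4}^2.
\]
The constant does not depend on $N$ and is locally bounded in $H$.
\end{lemma}

\begin{proof}
Let $\nu=12q$. Choose nonzero, nonnegative $\psi_1,\dots,\psi_\nu\in C_c^\infty(0,1)$ with disjoint supports. Put $\psi_{ik}=\psi_k(\cdot-i+1)$ and $e_{ik}=e_{\psi_{ik}}$. By \eqref{dual},
\begin{equation}\label{bessel}
\Big\|\sum_{i,k}t_{ik}e_{ik}\Big\|^2\le C\sum_{i,k}t_{ik}^2.
\end{equation}
By Lemma \ref{loc}, $D_{e_{ik}}X_j=0$ for $j\ne i$, while
\[
a_{ik}:=D_{e_{ik}}X_i=qd_qY^{(q-1)}(\psi_{ik}).
\]

We claim that $\Gamma_i=\sum_ka_{ik}^2$ satisfies $\E\Gamma_i^{-5}\le C$. Fix $i$. The vectors $e_{i1},\dots,e_{i\nu}$ are linearly independent, so we can write $W(g)=\sum_ky_k\langle g,e_{ik}\rangle+W'(g)$. Here $W'(g)$ is $W$ applied to the component of $g$ orthogonal to these vectors. The Gaussian vector $y$ is independent of $W'$, and its covariance is the inverse of their Gram matrix. By \eqref{bessel}, its density is at most $C$.

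Given $W'$, each $a_{ik}$ is a polynomial in $y$, and $\partial/\partial y_l$ acts on it as $D_{e_{il}}$. Lemma \ref{loc} gives $D_{e_{il}}a_{ik}=0$ for $l\ne k$, and $D_{e_{ik}}^{q-1}a_{ik}=q!\,d_q\int\psi_k^q$. Thus $a_{ik}$ is a polynomial of degree $q-1$ in $y_k$ alone, with a fixed positive leading coefficient. The inequality $|a_{ik}|\le\sqrt\eps$ forces $y_k$ to lie within $C\eps^{1/(2q-2)}$ of one of its roots. Hence, for $\eps\le1$,
\[
\PP(\Gamma_i\le\eps)\le C\eps^{\nu/(2q-2)}\le C\eps^6,
\]
which proves the claim.

Let $b_{ik}=a_{ik}/\Gamma_i$. Then $|b_{ik}|\le\Gamma_i^{-1/2}$ and $\|Db_{ik}\|_\HH\le3\Gamma_i^{-1}\sum_l\|Da_{il}\|_\HH$, as one sees by first replacing $\Gamma_i$ with $\Gamma_i+\eps$. So $\|b_{ik}\|_{1,4}\le C$. The field $u=\sum_{i,k}U_ib_{ik}e_{ik}$ satisfies $\langle DX_j,u\rangle=U_j$ for all $j$. Applying \eqref{bessel} to $u$ and to each coordinate of $Du$, we get
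\[
\E\|u\|^2+\E\|Du\|^2\le C\sum_{i,k}\|U_ib_{ik}\|_{1,2}^2\le C\sum_i\|U_i\|^2_{1,4}.
\]
Take $T=\delta(u)$. All the constants used are locally bounded in $H$.
\end{proof}

Taking constant $U_i$ gives $|\E\,\partial_i\phi(X)|\le C\|\phi\|_\infty$, so $X^\theta$ has a density $L_N^\theta$ \cite[Lemma 2.1.1]{Nu}. Next apply the lemma at index $h$, once with $U_i=X_i^h$ and once with $U_i=\dot X^h_i$, and condition on $X_1^h,\dots,X^h_N$. We obtain a centered $\R^2$-valued function $S_N^h$ of these variables such that
\begin{equation}\label{S}
\nabla_\theta\E\phi(X^\theta)=\E[S_N^h\,\phi(X^\theta)]\quad\text{for smooth }\phi,\qquad \E|S_N^h|^2\le CN.
\end{equation}
The identity determines $S_N^h$. It is the score, and its covariance matrix is the Fisher information. We write $S_N=S^H_N$. Integrate \eqref{S} along a segment and take the supremum over $|\phi|\le1$. For indices in a compact subset of $(\frac12,1)$, this gives
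\begin{equation}\label{TV}
\|L_N^\theta-L_N^{\theta'}\|_{L^1(\R^N)}\le C\sqrt N\,|\theta-\theta'|.
\end{equation}

\subsection{The score is close to a variation}
We choose an almost optimal flat variable by a Hilbert space argument. If its sum differed appreciably from the score, the difference could be made flat and used to improve it.

\begin{proposition}\label{score}
For every $\eps>0$ there is a smooth $f:\R^w\to\R^2$, for some $w$, such that the components of $F=f(X)$ are flat and
\begin{equation}\label{approx}
\limsup_{N\to\infty}N^{-1/2}\|S_N-\Sigma_NF\|\le\eps.
\end{equation}
\end{proposition}

\begin{proof}
We treat one coordinate of the score, still denoted $S_N$. Let $\mathcal L$ be the space of flat variables that are functions of $X_1,\dots,X_w$ for some $w$. By \eqref{S} and stationarity, $\E[S_N\,|\,X_{i+1},\dots,X_{i+w}]=\tau_iS_w$ for $0\le i\le N-w$. So $\ell(G)=\E[S_wG]$ is a well-defined linear form on $\mathcal L$, and
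\begin{equation}\label{ell}
(N-w+1)\,\ell(G)=\E[S_N\,\Sigma_NG].
\end{equation}
By \eqref{S} and \eqref{varb}, $|\ell(G)|\le C[G,G]^{1/2}$. Hence $\ell$ is represented by a vector in the Hilbert space completion of $(\mathcal L,[\cdot,\cdot])$, taken modulo null vectors.

The elements of $\mathcal L$ given by smooth functions are dense in this space. Indeed, for $w\ge w_0$, approximate $G$ in $L^2(\Omega)$ by $\phi(X)$ with $\phi\in C_c^\infty(\R^w)$, subtract $\sum_mc_m(\phi)P_m$, and use \eqref{coef} and \eqref{sum}. We may thus fix $F=f(X)\in\mathcal L$, with $f$ smooth on $\R^w$, such that
\begin{equation}\label{riesz}
|\ell(G)-[F,G]|\le\eps\,[G,G]^{1/2}\qquad\text{for all }G\in\mathcal L.
\end{equation}

Let $T=S_N-\Sigma_NF$ and $n=\lfloor N/w_0\rfloor$. Summing over the admissible $m\le M$, put
\[
G=T-\sum_mt_m\Lambda_nP_m,\qquad t_m=n^{-m\alpha/2}c_m(T).
\]
By \eqref{scal}, $\Lambda_nP_m$ is a polynomial in $X_1,\dots,X_N$. By \eqref{coef} and Proposition \ref{jets}, $G\in\mathcal L$ and $|t_m|\le C\|T\|$. Therefore $\|G\|\le C\|T\|$, and \eqref{sum} on the interval $[0,N]$ gives $[G,G]\le CN\|T\|^2$. These constants do not depend on $F$. Since $\E[S_NG]=\ell(G)$,
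\begin{equation}\label{three}
\|T\|^2=\big(\ell(G)-[F,G]\big)+\sum_{i\notin[0,N-w]}\E[G\,\tau_iF]+\sum_mt_m\E[T\Lambda_nP_m].
\end{equation}
By \eqref{riesz}, the first term is at most $C\eps\sqrt N\|T\|$.

For the second term, fix $\eta>0$. The indices for which $[i,i+w]$ is within distance $\eta N$ of $[0,N]$ form two runs of at most $\eta N+w+1$ integers. By \eqref{varb}, they contribute at most $C_F\sqrt{\eta N+w+1}\,\|G\|$. By \eqref{covc} with $r=w$ and $r'=N$, the other indices contribute at most
\[
C_{F,\eta}\|G\|\sum_{R>\eta N}\big(N^{\alpha/2}R^{-1-\alpha}+N^{\beta/2}R^{-\beta}\big)\le C_{F,\eta}N^{1-\beta/2}\|G\|.
\]
Since $\beta>1$ and $\eta$ is arbitrary, the second term is $o(\sqrt N)\|T\|$.

For the third term, \eqref{S} and self-similarity show that $\E[S_N\Lambda_nP_m]$ is a partial derivative at $(0,H)$ of
\[
(\vartheta,h)\mapsto\E\,p_m\big(e^\vartheta n^{h-H}(X_1^h,\dots,X^h_{w_0})\big).
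\]
It is therefore $O(\log N)$. Also $\E[\Sigma_NF\cdot\Lambda_nP_m]=o(\sqrt N)$, by Proposition \ref{clt}(c) applied at $nw_0=N+O(1)$ with $P=\Lambda_{1/w_0}P_m$. So the third term is $o(\sqrt N)\|T\|$ as well.

Thus \eqref{three} gives $\|T\|\le(C\eps+o(1))\sqrt N$, with $C$ independent of $\eps$.
\end{proof}

Let $\eps\to0$, and apply \eqref{varb} and Proposition \ref{clt}(a) to linear combinations of the components of $F$. We conclude that there is a matrix $\I$ with
\begin{equation}\label{I}
N^{-1}\E[S_NS_N^{\top}]\to\I,\qquad N^{-1/2}S_N\to\mathcal N(0,\I)\quad\text{in law}.
\end{equation}
For smooth $f$, let $J_f$ be the derivative of $\theta\mapsto\E f(X^\theta)$ at $(0,H)$. If $f$ is as in Proposition \ref{score}, then \eqref{ell} gives
\begin{equation}\label{J}
J_f=\lim_N N^{-1}\E[(\Sigma_NF)\,S_N^\top]=\I+O(\eps).
\end{equation}
If $G=g(X)$ is flat and $g$ is smooth, then \eqref{ell} and the Cauchy--Schwarz inequality give
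\begin{equation}\label{CR}
(J_gv)^2\le(v\cdot\I v)\,[G,G],\qquad v\in\R^2.
\end{equation}
For $G_0$ and $G_1$, the functions $\E g(X^\theta)$ are $e^{2\vartheta}\pi_H(4^h)-1$ and $e^{2\vartheta}\pi_H(4^h)(4^h-4^H)$. Their gradients at $(0,H)$ have the forms $(2,*)$ and $(0,4^H\log4)$, and so are linearly independent. Hence $\I$ is positive definite, and $[G_0,G_0]$ and $[G_1,G_1]$ are positive.

\subsection{Local asymptotic normality}

\begin{proposition}\label{lan}
Let $\theta=(0,H)$, and let $v=v_N$ be a bounded sequence in $\R^2$. The expansion
\[
\log\frac{L_N^{\theta+v/\sqrt N}(X)}{L_N^\theta(X)}=\frac{v\cdot S_N}{\sqrt N}-\frac12\,v\cdot\I v+o_\PP(1)
\]
holds for every $H$ if the second coordinate of $v$ is zero. For $H$ outside a Lebesgue null set, it holds for all bounded sequences $v$.
\end{proposition}

\begin{proof}
Write $\theta_s=(\vartheta_s,h_s)=\theta+sv/\sqrt N$ for $0\le s\le1$. For $f:\R^w\to\R^2$ put
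\begin{gather*}
\xi(x)=N^{-1/2}\sum_{i=0}^{N-w}f(x_{i+1},\dots,x_{i+w}),\\
\mathcal E_N(s)=\E\big|N^{-1/2}S_N^{h_s}-\xi(X^{\theta_s})+s\I v\big|.
\end{gather*}
In Steps 1 and 2 we show that, for each $\eps\in(0,1)$, the function $f$ in Proposition \ref{score} can be chosen so that
\begin{equation}\label{path}
\limsup_{N\to\infty}\int_0^1\min\{\mathcal E_N(s),1\}\,ds\le C\eps.
\end{equation}

\emph{Step 1: the scale direction.} Let $\Xi$ be an $L^1(\Omega)$-valued map that vanishes at $\theta$ and is differentiable there. Its first-order expansion and the ergodic theorem give
\begin{equation}\label{erg}
N^{-1/2}\sum_{i=0}^{N-w}\tau_i\,\Xi(\theta_s)=s\,\E[\Xi'(\theta)]\,v+o(1)
\end{equation}
in $L^1(\Omega)$, uniformly in $s$. Take any $f$ as in Proposition \ref{score}, and let $\Xi(\theta')=f(X^{\theta'})-f(X)$. Then $\xi(X^{\theta_s})=\xi(X)+sJ_fv+o(1)$. If the second coordinate of $v$ is zero, then $h_s=H$, and \eqref{path} follows from \eqref{approx} and \eqref{J}.

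\emph{Step 2: all directions, for almost every $H$.} Discard the countably many indices for which $1/\alpha$ is an integer. For smooth $\phi$, the coefficient $c_n^h(\phi)$ is $C^1$ in $h$, by differentiation under the expectation in \eqref{Phi}. Each remaining index thus has a neighborhood $U$ on which $M$ is constant and the matrix $(c_n^h(p_m))$ is invertible. Here $n,m\le M$ are admissible, and the $p_m$ are the polynomials chosen at that index. Countably many such $U$ cover the remaining indices.

For each $U$ and each $w\ge w_0$, let $\phi$ range over a countable uniformly dense subset of $C_c^\infty(\R^w;\R^2)$. Solving a linear system gives $C^1$ functions $\lambda_m:U\to\R^2$ such that
\[
f_h=\phi-\sum_m\lambda_m(h)p_m
\]
makes $f_h(X^{(0,h)})$ flat at index $h$, for all $h\in U$. This defines countably many families $(f_h)$. For each of them put
\[
\mathcal D_N(h)=N^{-1/2}\|S_N^h-\Sigma_Nf_h(X^{(0,h)})\|,\qquad \mathcal D^*_n=\sup_{N\ge n}\min\{\mathcal D_N,1\}.
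\]
These functions are measurable. Indeed, if $T$ is a square-integrable function of $X^{(0,h)}$, then $\|T\|^2$ is the supremum of $2\E[T\cdot g(X^{(0,h)})]-\E|g(X^{(0,h)})|^2$ over $g\in C_c^\infty$. In our case these expressions are continuous in $h$, by \eqref{S}.

Almost every $H$ is a Lebesgue point of all the functions $\mathcal D_n^*$ defined near it. Fix such an $H$. The map $\phi(X)\mapsto f_H(X)$ extends to an $L^2$-continuous projection onto the flat functions of $X_1,\dots,X_w$. By Proposition \ref{score} and \eqref{varb}, one of our families therefore satisfies $\limsup_N\mathcal D_N(H)\le\eps$. Take $f=f_H$, and apply \eqref{erg} to
\[
\Xi(\vartheta,h)=f_H(X^{(\vartheta,h)})-f_h(X^{(0,h)}).
\]
The last term is centered for all $h$, so $\E\,\Xi'(\theta)=J_f$. With \eqref{J}, we obtain $\mathcal E_N(s)\le\mathcal D_N(h_s)+C\eps+o(1)$, uniformly in $s$. For each $n$, the Lebesgue point property gives
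\[
\limsup_N\int_0^1\min\{\mathcal D_N(h_s),1\}\,ds\le\lim_N\int_0^1\mathcal D_n^*(h_s)\,ds=\mathcal D_n^*(H).
\]
Letting $n\to\infty$ proves \eqref{path}.

\emph{Step 3: from the score to the likelihood.} Let $\chi\in C_c^\infty(\R^2)$ satisfy $0\le\chi\le1$, with $\chi=1$ on the ball of radius $R$. Put
\[
\zeta_s=\chi(\xi)\exp\big(-s\,v\cdot\xi+\tfrac12s^2\,v\cdot\I v\big).
\]
For $\phi\in C_c^\infty(\R^N)$ with $|\phi|\le1$, \eqref{S} gives
\[
\frac d{ds}\E\big[(\phi\zeta_s)(X^{\theta_s})\big]=\E\Big[(\phi\zeta_s)(X^{\theta_s})\;v\cdot\big(N^{-1/2}S_N^{h_s}-\xi(X^{\theta_s})+s\I v\big)\Big].
\]
Both $\zeta_s$ and $\zeta_s\xi$ are bounded by a constant $C_R$ independent of $f$, and $\E|S_N^{h_s}|\le C\sqrt N$. So the right side is at most $C_R\min\{\mathcal E_N(s),1\}$ in absolute value. Integrate in $s$ and take the supremum over $\phi$. By \eqref{path},
\[
\limsup_N\|\zeta_1L_N^{\theta_1}-\zeta_0L_N^\theta\|_{L^1(\R^N)}\le C_R\,\eps.
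\]
In particular, with all functions evaluated at $X$,
\[
\limsup_N\E\Big[1_{\{|\xi|\le R\}}\Big|\frac{L_N^{\theta_1}}{L_N^\theta}\,e^{-v\cdot\xi+v\cdot\I v/2}-1\Big|\Big]\le C_R\,\eps.
\]
By \eqref{approx}, $\limsup_N\|\xi(X)-N^{-1/2}S_N\|\le\eps$, and hence $\limsup_N\PP(|\xi(X)|>R)\le C/R^2$. Let $\eps\to0$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
The claims about $\I$ follow from \eqref{I} and \eqref{CR}. By self-similarity, the observed increments have density $L_N^\theta$ with $\theta=(\log(\sigma N^{-H}),H)$. Rescaling the data translates the first coordinate of $\theta$ and leaves likelihood ratios unchanged. So Proposition \ref{lan} applies at $\theta$, and gives the LAN statement of (iii).

If $\sigma$ is known, replacing $H$ by $H+t_N/r_N$, with $t_N$ bounded, moves $\theta$ by $(-t_N/\sqrt N,\,t_N/r_N)$. By \eqref{TV}, omitting the second coordinate of this displacement changes the likelihood ratio by $O(1/\log N)$ in $L^1(\Omega)$. The first case of Proposition \ref{lan} now gives the LAN statement of (i), at every $H$.

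The lower bounds in (i) and (iii) follow from the H\'ajek--Le Cam theorem \cite[Theorem 3.11.5]{VW}. It states that, under LAN with nonsingular information, the local asymptotic minimax quadratic risk for a coordinate is at least the corresponding diagonal entry of the inverse information.

To attain these variances we use Le Cam's construction \cite{LY}. Let $r_N$ denote the relevant rate and $d\in\{1,2\}$ the dimension of the parameter. Start from $\hat H_N$ if $d=1$, and from the pair formed by the left side of \eqref{pilot} and $\check H_N$ if $d=2$. Round this estimator to the nearest point $\bar\theta$ of $r_N^{-1}\mathbb Z^d$. Interpolate the log-likelihood by a polynomial of degree two at the points $\bar\theta+u/r_N$, where $u$ has nonnegative integer coordinates with sum at most $2$. Take the maximizer of this polynomial, or $\bar\theta$ if it is not defined.

With probability arbitrarily close to one, $\bar\theta$ belongs to a deterministic set of boundedly many points within $O(1/r_N)$ of the true parameter. The LAN expansion therefore holds at the interpolation points. In the local parameter, the polynomial equals a constant plus the quadratic in that expansion, up to $o_\PP(1)$ in its coefficients. Its maximizer is thus the inverse information applied to $\xi_N$, plus $o_\PP(1)$. This gives the stated limit laws.

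Finally, the two parameters in (ii) give the same first coordinate of $\theta$. By \eqref{TV}, their densities are within distance $1$ in $L^1$ if $c$ is small. The two error probabilities of any test between them then sum to at least $\frac12$. Apply this to the test that selects the index nearer to the estimator.
\end{proof}

\begin{thebibliography}{99}
\bibitem{As} O.J. Assaad (2026): Quadratic variations of rough generalized Hermite processes: hidden long memory and a universal Gaussian boundary field. arXiv:2609.27789.
\bibitem{ALT} A. Ayache, L. Loosveldt and C.A. Tudor (2026): Modified weighted power variations of the Hermite process and applications to integrated volatility. arXiv:2601.02025.
\bibitem{AT} A. Ayache and C.A. Tudor (2024): Asymptotic normality for a modified quadratic variation of the Hermite process. \emph{Bernoulli} \textbf{30}. arXiv:2304.10947.
\bibitem{BM} P. Breuer and P. Major (1983): Central limit theorems for non-linear functionals of Gaussian fields. \emph{J. Multivariate Anal.} \textbf{13}, 425--441.
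\bibitem{BF} A. Brouste and M. Fukasawa (2018): Local asymptotic normality property for fractional Gaussian noise under high-frequency observations. \emph{Ann. Statist.} \textbf{46}. arXiv:1610.03694.
\bibitem{CTV} A. Chronopoulou, C.A. Tudor and F.G. Viens (2008): Self-similarity parameter estimation and reproduction property for non-Gaussian Hermite processes. arXiv:0807.1208.
\bibitem{CTV2} A. Chronopoulou, C.A. Tudor and F.G. Viens (2009): Variations and Hurst index estimation for a Rosenblatt process using longer filters. \emph{Electron. J. Stat.} \textbf{3}. arXiv:0912.3148.
\bibitem{DM} R.L. Dobrushin and P. Major (1979): Non-central limit theorems for non-linear functionals of Gaussian fields. \emph{Z. Wahrsch. verw. Gebiete} \textbf{50}, 27--52.
\bibitem{DRZ} M.-C. D\"uker, M.D. Ruiz-Medina and P. Zoubouloglou (2026): A Dobrushin--Major--Taqqu theorem for Hilbert space-valued random variables. arXiv:2611.06011.
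\bibitem{DZ} M.-C. D\"uker and P. Zoubouloglou (2024): Breuer--Major theorems for Hilbert space-valued random variables. arXiv:2405.11452.
\bibitem{GNNS} V. Garino, I. Nourdin, D. Nualart and M. Salamat (2021): Limit theorems for integral functionals of Hermite-driven processes. \emph{Bernoulli} \textbf{27}.
\bibitem{Go} E. Gobet (2001): Local asymptotic mixed normality property for elliptic diffusion: a Malliavin calculus approach. \emph{Bernoulli} \textbf{7}, 899--912.
\bibitem{HH} H.-C. Ho and T. Hsing (1997): Limit theorems for functionals of moving averages. \emph{Ann. Probab.} \textbf{25}, 1636--1669.
\bibitem{Ja} S. Janson (1997): \emph{Gaussian Hilbert Spaces.} Cambridge University Press.
\bibitem{LY} L. Le Cam and G.L. Yang (2000): \emph{Asymptotics in Statistics: Some Basic Concepts.} Second edition, Springer.
\bibitem{LT} L. Loosveldt and C.A. Tudor (2024): Modified wavelet variation for the Hermite processes. arXiv:2403.05140.
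\bibitem{Mo} E. Moldavskaya (2026): Malliavin smoothness of Hermite processes of arbitrary order and their Wiener integrals. arXiv:2609.13320.
\bibitem{NP} I. Nourdin and G. Peccati (2012): \emph{Normal Approximations with Malliavin Calculus.} Cambridge University Press.
\bibitem{Nu} D. Nualart (2006): \emph{The Malliavin Calculus and Related Topics.} Second edition, Springer.
\bibitem{Ta} M.S. Taqqu (1979): Convergence of integrated processes of arbitrary Hermite rank. \emph{Z. Wahrsch. verw. Gebiete} \textbf{50}, 53--83.
\bibitem{TV} C.A. Tudor and F.G. Viens (2009): Variations and estimators for self-similarity parameters via Malliavin calculus. \emph{Ann. Probab.} \textbf{37}, 2093--2134.
\bibitem{VW} A.W. van der Vaart and J.A. Wellner (1996): \emph{Weak Convergence and Empirical Processes.} Springer.
\end{thebibliography}
\end{document}
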